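\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\D}{\mathbb D}\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}\renewcommand{\sl}{\mathfrak{sl}}\renewcommand{\d}{\mathrm d}\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\mc}{\mathcal}\newcommand{\eps}{\varepsilon}
\newcommand{\kk}{\mathsf k}\newcommand{\bu}{\mathbf u}\newcommand{\bv}{\mathbf v}
\newcommand{\ps}[1]{\langle #1\rangle}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}

\title[One-point functions of boundary Toda CFT]{Exact one-point functions of boundary Toda Conformal Field Theory with Cardy boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

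\begin{document}

\begin{abstract}
Cercl\'e and Huguenin constructed Toda Conformal Field Theories with Cardy boundary conditions from the path integral. We compute the bulk one-point function of these models on the disk, and compare it with the bootstrap prediction of Fateev and Ribault. For every $\sl_n$ and every coupling constant $\gamma\in(0,\sqrt2)$, we prove a product formula when the bulk potential of a middle root is switched off, which makes the path integral converge. For $\sl_3$ with both potentials and $\gamma<1/2$, we determine the joint distribution of the two areas and obtain the full Fateev--Ribault formula.

A special case is a two-dimensional Fyodorov--Bouchaud formula: the total mass of a certain Gaussian Multiplicative Chaos on the disk is a product of powers of three independent Gamma variables.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Boundary states of Toda Conformal Field Theories}

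\subsubsection{From Liouville to Toda theory}
A boundary condition of a Conformal Field Theory (CFT hereafter) is recognized by its bulk one-point function on the disk. For Liouville theory this is the FZZ formula \cite{FZZ}. Without bulk potential it reduces to the Fyodorov--Bouchaud formula \cite{FB} for Gaussian Multiplicative Chaos (GMC) on the circle, proved by Remy \cite{Re}. The general case is due to Ang--Remy--Sun \cite{ARS}, and was followed by the other structure constants \cite{ARSZ} and the bootstrap \cite{GRW}.

Much less is known in higher rank. Cercl\'e computed a family of three-point functions of the $\sl_3$ theory on the sphere \cite{Ce1,Ce2}, and asked in \cite{Ce2} for analogues of the Fyodorov--Bouchaud formula. Cercl\'e and Huguenin constructed the boundary theory \cite{CH} and derived differential equations for $\sl_3$ with Neumann boundary conditions \cite{CH2}. The main novelty of \cite{CH} is a second class of models, with \emph{Cardy boundary conditions}. Our purpose is to determine which boundary states they describe.

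\subsubsection{Cardy boundary conditions from the path integral}
Let $e_i=h_i-h_{i+1}$, $1\le i<n$, be the simple roots of $\sl_n$, with $|e_i|^2=2$. Let $\rho$ be the Weyl vector and $\tau e_i=e_{n-i}$. Fix $\gamma\in(0,\sqrt2)$ and put $Q=(\gamma+\frac2\gamma)\rho$, $m=\lceil n/2\rceil$ and $r=\lfloor n/2\rfloor$. The Cardy Gaussian Free Field on the unit disk $\D$ has covariance
\[
\E[\ps{a,X(u)}\ps{b,X(v)}]=-\ps{a,b}\log|u-v|-\ps{a,\tau b}\log|1-u\bar v|.
\]
Given a weight $\alpha$ inserted at the origin, define the areas and, for even $n$, the length
\[
A_i=\lim_{\eps\to0}\int_\D|u|^{-\gamma\ps{\alpha,e_i}}\eps^{\gamma^2}e^{\gamma\ps{e_i,X_\eps(u)}}\d^2u,\qquad
L=\lim_{\eps\to0}\int_0^{2\pi}\eps^{\frac{\gamma^2}2}e^{\frac\gamma2\ps{e_m,X_\eps(e^{i\theta})}}\d\theta,
\]
where $X_\eps$ is the (semi)circle average. The length $L$ is the only boundary potential allowed in the conformally covariant model of \cite{CH}. For odd $n$ there is none, and we put $L=0$. Up to the free-field partition function, the one-point function is
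\begin{equation}\label{eq:U}
U(\alpha)=\int_{\{\tau c=c\}}e^{\ps{\alpha-Q,c}}\,\E\Big[\exp\Big(-\sum_{i}\mu_ie^{\gamma\ps{e_i,c}}A_i-\mu_\partial e^{\frac\gamma2\ps{e_m,c}}L\Big)\Big]\d c .
\end{equation}
Here $\d c$ is Lebesgue measure in the coordinates $\gamma\ps{e_j,c}$, $j<n/2$, together with $\frac\gamma2\ps{e_m,c}$ if $n$ is even. We use throughout the notations
\begin{gather*}
P_i=\frac{\ps{\alpha-Q,h_i}}\gamma,\quad P_{ij}=P_i-P_j,\quad \nu_i=P_{i+1}-P_i,\quad s_j=\sum_{i\le j}(P_i-P_{n+1-i}),\\
g=\frac{\gamma^2}2,\qquad l(x)=\frac{\Gamma(x)}{\Gamma(1-x)},\qquad \Lambda=\pi l(g),\qquad f(x)=\Gamma(x)\Gamma(1+gx).
\end{gather*}
The Seiberg bounds for \eqref{eq:U} require $s_j>0$ for $j\le r$, and $\nu_i>0$ whenever $\mu_i>0$. Since $s_1=-\sum_i\nu_i$, they cannot hold if all the $\mu_i$ are positive. As in Liouville theory, one must either switch off a bulk potential or subtract divergent terms.

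\subsubsection{The prediction of Fateev and Ribault}
Fateev and Ribault \cite{FR} obtained one-point functions of the $\sl_3$ theory from the bootstrap. The extension to $\sl_n$ is written in \cite[(2.18), (2.22)]{Fre}. For $I\subset\{1,\dots,n\}$, write $i\sim j$ when $i,j$ are both in $I$ or both outside $I$, and set
\[
\mc F_I(P)=\prod_{i<j,\ i\not\sim j}f(P_{ij})\Big/\prod_{i<j,\ i\sim j}f(P_{ji}).
\]
By Euler's reflection formula, the prediction for the basic one-parameter family of branes attached to $\mathfrak S_m\times\mathfrak S_{n-m}$ is a constant multiple of
\begin{equation}\label{eq:FR}
\prod_{k<n}(\Lambda\mu_k)^{-(P_1+\dots+P_k)}\sum_{|I|=m}\zeta^{\sum_{i\in I}P_i}\,\mc F_I(P),
\end{equation}
where $\zeta$ labels the brane.

\subsection{Statements of the main results and perspectives}

\subsubsection{The one-point function in every rank}
When $\mu_m=0$, the path integral converges and equals a single term of \eqref{eq:FR}. Write $\mc F=\mc F_{\{1,\dots,m\}}$.

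\begin{thm}\label{thm:main}
Let $n\ge3$ and $\gamma\in(0,\sqrt2)$. Take $\mu_m=0$ and $\mu_i=\mu>0$ for $i\ne m$, with $\mu_\partial>0$ if $n$ is even. Assume the Seiberg bounds, which read
\begin{equation}\label{eq:cone}
P_{m+1}<\dots<P_n<P_1<\dots<P_m.
\end{equation}
Then
\[
U(\alpha)=\begin{cases}(\Lambda\mu)^{-(s_1+\dots+s_r)}\,\mc F(P)& n\text{ odd},\\[1mm]
(\Lambda\mu)^{-(s_1+\dots+s_{r-1})}\Big(\dfrac{2\pi\mu_\partial}{\Gamma(1-g)}\Big)^{-s_r}\mc F(P)& n\text{ even}.\end{cases}
\]
\end{thm}

For $n=2$ the same formula is Remy's theorem. In the formal limit $\gamma\to0$ it becomes Stade's evaluation of the archimedean Rankin--Selberg integrals for $GL_m\times GL_{n-m}$ \cite{St}.

\subsubsection{A Fyodorov--Bouchaud formula in dimension two}
For $n=3$ the parameters $\nu=\nu_1$ and $s=s_1$ are independent, and the theorem says that
\begin{equation}\label{eq:FB}
\E[A_1^{-s}]=\Lambda^{-s}\,\Gamma(1+gs)\,f(\nu+s)/f(\nu)\qquad\text{for all }s>0.
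\end{equation}
This Mellin transform determines the law of $A_1$. In the usual normalization of GMC we obtain the following.

\begin{coro}\label{cor:FB}
Let $h$ be the centered Gaussian field on $\D$ with covariance $-\log|u-v|+\frac12\log|1-u\bar v|$. Let $\hat\gamma\in(0,2)$ and $a<\frac{\hat\gamma}2+\frac2{\hat\gamma}$. Put $g=\hat\gamma^2/4$ and $\nu=\frac2{\hat\gamma}(\frac{\hat\gamma}2+\frac2{\hat\gamma}-a)$. Then
\[
\lim_{\eps\to0}\int_\D|u|^{-\hat\gamma a}\eps^{\hat\gamma^2/2}e^{\hat\gamma h_\eps(u)}\d^2u\ \overset{\text{(law)}}=\ \frac{\pi\Gamma(g)}{\Gamma(1-g)}\;\mathsf G_1^{-g}\,\mathsf G_\nu^{-1}\,\mathsf G_{1+g\nu}^{-g},
\]
where the three factors are independent and $\mathsf G_x$ is a Gamma variable of shape $x$.
\end{coro}

The DOZZ formula gives one moment of a two-dimensional chaos for each choice of weights; see \cite{Os} for the problem of finding a whole law. We are not aware of an earlier explicit law for the total mass of a two-dimensional GMC under its Gaussian measure.

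\subsubsection{The Fateev--Ribault formula for $\sl_3$}
For $n=3$ we can keep both potentials. The two areas then follow independent power laws.

\begin{thm}\label{thm:sl3}
Let $n=3$, $\gamma<\frac12$, $\nu_1,\nu_2\in(0,1)$ and $p=\nu_1+\nu_2$. For every measurable $F\ge0$,
\[
\int_\R e^{-pc}\,\E[F(e^cA_1,e^cA_2)]\,\d c=\mathsf c\iint_{\R_+^2}F(a_1,a_2)\frac{\d a_1\,\d a_2}{a_1^{1+\nu_1}a_2^{1+\nu_2}},
\]
where $\mathsf c=\Lambda^p\,\Gamma(1-g\nu_1)\Gamma(1-g\nu_2)/f(p)$.
\end{thm}

To define \eqref{eq:U} for $\mu_1,\mu_2>0$, insert the identity
\[
e^{-a-b}=e^{-a}+(1-e^{-a})(1-e^{-b})+e^{-b}-1
\]
and discard the constant, as is done in Liouville theory \cite{ARS}. The first and third terms are the one-point functions of Theorem \ref{thm:main}, continued meromorphically in $\alpha$. The second converges and is computed by Theorem \ref{thm:sl3}. This gives
\begin{equation}\label{eq:FR3}
U(\alpha)=\Lambda^p\big(\mu_1^p\,\mc F_{\{1,2\}}+\mu_1^{\nu_1}\mu_2^{\nu_2}\,\mc F_{\{1,3\}}+\mu_2^p\,\mc F_{\{2,3\}}\big),
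\end{equation}
which is exactly \eqref{eq:FR} with $\zeta=\mu_2/\mu_1$. So the Cardy path integral realizes the one-parameter family of simply degenerate branes of \cite{FR}.

\subsubsection{Method of proof}
As in \cite{KRV,Re,Ce2}, we insert a degenerate field and derive shift equations. We obtain its differential equation for all $n$ at once, by integrating by parts along chains of screening charges. This is a version for GMC of Aomoto's method \cite{Ao} and of the Miura transform \cite{FL}. Since the cone \eqref{eq:cone} is unbounded, the Bohr--Mollerup argument replaces the dual shift equation. For Theorem \ref{thm:sl3} we move the degenerate field along the boundary instead.

\subsubsection{Further perspectives}
We expect Theorem \ref{thm:sl3} to hold for all $\gamma<\sqrt2$, but our proof needs positive moments of the chaos. For $n\ge4$ we do not treat the model with all bulk potentials, whose definition requires further subtractions.

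\section{Background and notations}

\subsection{Gaussian Multiplicative Chaos}
We use Girsanov's theorem, Kahane's convexity inequality and the following moment bounds \cite{RV,DKRV}. Let $Y$ have covariance $-4g\log|u-v|+O(1)$ on a ball. The total mass of its Wick exponential ${:}e^Y{:}$ has all negative moments. Moreover
\begin{equation}\label{eq:mom}
\E\Big[\Big(\int|u-u_0|^{-2g\beta}{:}e^{Y(u)}{:}\,\d^2u\Big)^q\Big]<\infty\quad\text{for }0<q<\min\big(\tfrac1g,\tfrac1g+1-\beta\big).
\end{equation}
Remy's theorem \cite{Re} states that $\E[L^q]=(2\pi/\Gamma(1-g))^q\,\Gamma(1-gq)$ for $q<1/g$.

\subsection{Unfolding the disk}
From now on $n=2r+1$ is odd, except in Subsection \ref{sec:even}. We view $\C^*$ as a cylinder, with $u=e^{-t+i\theta}$, $\d u=\d t\,\d\theta$ and $u^*=1/\bar u$. Let $d(u,v)$ be the cylinder distance and $d(u)$ the distance to the unit circle, both truncated at $1$. Put $\vartheta_u=u\partial_u$ and $\bar\vartheta_u=\bar u\partial_{\bar u}$.

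For $1\le j\le r$, let $Y_j(u)=\gamma\ps{e_j,X(u)}$ inside the unit circle and $Y_j(u)=\gamma\ps{e_{n-j},X(u^*)}$ outside. With $G(u,v)=\log\frac{(1\vee|u|)(1\vee|v|)}{|u-v|}$ we have
\begin{equation}\label{eq:cov}
\E[Y_i(u)Y_j(v)]=2g\ps{e_i,e_j}G(u,v)-2g\,\mathbf 1_{i=j=r}\,G(u,v^*).
\end{equation}
Split $Y_j$ into its circle average $B_j(t)$, a Brownian motion of variance $4g|t|$, and its independent lateral part $Y_j^\perp$. Let $\nu_j(u)$ equal $\nu_j$ inside the circle and $\nu_{n-j}$ outside, and set
\[
b_j(t)=B_j(t)-2g\nu_j(u)|t|,\qquad \mathsf L_j(\d u)=\varpi_j(u)\,{:}e^{Y_j^\perp(u)}{:}\,\d u,\qquad \mathsf M_j=e^{b_j}\mathsf L_j .
\]
Here $\varpi_r=(1-e^{-2|t|})^g$ and $\varpi_j=1$ for $j<r$. The measure $\mathsf M_j$ has mass $A_j$ inside the circle and $A_{n-j}$ outside.

Until Section \ref{sec:sl3} we restrict $\mathsf M_r$ to $\D$, and write $Z_j$ for the total mass of $\mathsf M_j$. Integrating over $c$ in \eqref{eq:U}, Theorem \ref{thm:main} for odd $n$ becomes
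\begin{equation}\label{eq:goal}
\mc U(P)\coloneqq\prod_{j\le r}\Gamma(s_j)\;\E\Big[\prod_{j\le r}Z_j^{-s_j}\Big]=\Lambda^{-\sum s_j}\mc F(P).
\end{equation}
Both sides depend only on the $P_{ij}$. We therefore let $P$ range over the convex cone $\mc C\subset\R^n$ defined by \eqref{eq:cone}, and denote by $(\epsilon_i)$ the canonical basis of $\R^n$.

\subsection{Analyticity in the weights}
Let $Z_j^T$ be the mass of $\{|t|\le T\}$.

\begin{lemma}\label{lem:an}
Let $\varphi_P(Z)$ be smooth in $Z$ and holomorphic in $P$ near a real point $P^0$ at which all the $b_j$ have negative drift. Suppose that $|\varphi_P|+\sum_j|Z_j\partial_j\varphi_P|$ is bounded on $\prod_j[Z_j^1,Z_j^\infty]$, uniformly in $P$, by a variable in $L^{q}(\P_{P^0})$ with $q>1$. Then $P\mapsto\E_P[\varphi_P(Z)]$ is real analytic at $P^0$. In particular $\mc U$ is real analytic on $\mc C$.
\end{lemma}
\begin{proof}
We follow \cite{KRV}. We have $\E_P[\varphi_P(Z^T)]=\E_{P^0}[D_T\varphi_P(Z^T)]$, where the Girsanov density $D_T$ of the change of drift is entire in $P$. Its $L^{q'}$ norms are at most $e^{C_{q'}|P-P^0|^2T}$. By the negative drift, $\log(Z_j^{T+1}/Z_j^T)\le e^{-cT}$ outside an event of probability $Ce^{-cT}$. By H\"older's inequality the increments in $T$ are $O(e^{C|P-P^0|^2T-c'T})$. They are thus summable on a complex neighborhood of $P^0$.
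\end{proof}

\section{A differential equation for the degenerate field}\label{sec:ode}

In this section $P\in\mc C$ with $s_1>1+1/g$, and $g\neq\frac12$.

\subsection{Screening particles}
We insert the field $V_{-\gamma h_1}$ at $z\in\C^*$. That is, we multiply $\mathsf M_1$ by $e^{-2gG(z,\cdot)}$, keep the notation $\mathsf M_j,Z_j$, and set
\[
H(z)=\E[\varphi(Z)],\qquad \varphi(Z)=w(z)\prod_{j\le r}\Gamma(-N_j)Z_j^{N_j},\qquad N_j=1-s_j<0.
\]
The prefactor is $w(z)=|z|^{2gP_1}$ for $|z|\le1$ and $w(z)=|z|^{2g(P_n+1)}$ for $|z|\ge1$. The function $H$ is radial, and $H\le Cw$ by the negative moments.

If the $N_j$ were positive integers, $H$ would be a multiple of a Coulomb integral over $N_j$ particles of type $j$. We keep this language. For a sum over \emph{distinct} particles of types $j_1,\dots,j_k$, define
\begin{equation}\label{eq:av}
\av{\textstyle\sum F(u_1,\dots,u_k)}=\E\Big[\partial_{j_1}\cdots\partial_{j_k}\varphi(Z)\int F\prod_a\mathsf M_{j_a}(\d u_a)\Big].
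\end{equation}
A general sum is first split according to which particles coincide. By Euler's relation, summing $1$ over all particles of type $j$ multiplies any bracket by $N_j$.

We regard $z$ as the only particle of type $0$. A particle of type $j$ at $u$ gives two \emph{points}: one of \emph{color} $j$ at $u$, and one of color $n-j$ at $u^*$. Let $\mc X_j$ be the set of points of color $j$, for $0\le j\le n$. Its formal cardinality is $N_j$, with $N_0=1$ and $N_{n-j}=N_j$, so that
\begin{equation}\label{eq:N}
N_k-N_{k+1}=P_{k+1}-P_{n-k}.
\end{equation}
A \emph{chain} of length $k$ is a sequence $(u_0,\dots,u_k)$ with $u_j\in\mc X_j$. Its \emph{edges} are the pairs $(u_{j-1},u_j)$. An \emph{extra edge} joins some $u_j$ to a point $v\in\mc X_{i}\setminus\{u_{i}\}$, where $i=j\pm1\le k$. The next lemma is proved in Appendix \ref{app:int}.

\begin{lemma}\label{lem:int}
Consider one chain of length at most $n$, or two chains of lengths at most $r$, with at most one extra edge. The product of $d(u,v)^{-1}$ over all edges is absolutely integrable in \eqref{eq:av}, with $z$ integrated over any compact subset of $\C^*$.
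\end{lemma}

\subsection{Loop equations}
Let $\kk(u,v)=\frac12\frac{u+v}{u-v}$, and for $u\in\mc X_j$ put
\[
\Omega_j(u)=\kappa_j+g\sum_{v\in\mc X_{j-1}\cup\mc X_{j+1}}\kk(u,v)-2g\sum_{v\in\mc X_j\setminus\{u\}}\kk(u,v).
\]
The constants are $\kappa_0=\frac g2(1+P_1+P_n)$ and $\kappa_j=\frac g2(\nu_j-\nu_{n-j})$ for $0<j<n$.

\begin{lemma}\label{lem:loop}
Let $F$ be a function of points $u_i$ of distinct colors $i$, one of which is $j$. Assume that $F$ is smooth and bounded on the cylinder, with bounded derivatives. Put
\[
D_jF=\vartheta_{u_j}F-\mathbf 1_{\{u_{n-j}=u_j^*\}}\bar\vartheta_{u_{n-j}}F+\Omega_j(u_j)F .
\]
Then $\av{\sum D_jF}=0$ for $0<j<n$, and $\av{\sum D_0F}=\vartheta_z\av{\sum F}$ as distributions. The last sum in $\Omega_j$ is understood after symmetrization in $(u_j,v)$.
\end{lemma}
\begin{proof}
First smooth the lateral fields in $\theta$ by a Poisson kernel, keeping $\varpi_j$ unchanged. Then $\vartheta_uG(u,v)=-\frac12\kk_\eps(u,v)-\frac14\varsigma(u)$, where $\varsigma=1$ inside the circle and $\varsigma=-1$ outside. The kernel $\kk_\eps$ is antisymmetric, satisfies $|\kk_\eps|\le C/d$, and tends to $\kk$.

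By Girsanov's theorem, the density of the particles in \eqref{eq:av} is
\begin{equation}\label{eq:dens}
\prod_{a\ge1}e^{-2g(\nu_{j_a}(u_a)-1)|t_a|}\varpi_{j_a}(u_a)\prod_{0\le a<b}e^{C_{ab}}\ \E\big[\partial_{j_1}\cdots\partial_{j_k}\varphi(Z^\bu)\big].
\end{equation}
Here $C_{ab}$ is the covariance \eqref{eq:cov}, with $u_0=z$ and $\ps{e_0,e_j}=-\delta_{j1}$, and $Z^\bu$ denotes the masses for the shifted field.

Apply $\vartheta_u$ to \eqref{eq:dens}, for a particle $u$ of type $j\ge1$. Differentiating the expectation creates one more particle, and $\vartheta_u\log\varpi_r=g\kk(u,u^*)+\frac g2\varsigma$. We thus obtain the two sums in $\Omega_j$, plus the term
\[
g\,\varsigma(u)\big(\nu_j(u)-N_j+\tfrac12N_{j-1}+\tfrac12N_{j+1}\big).
\]
By \eqref{eq:N} this equals $\kappa_j$ on both sides of the circle. For type $0$ the corresponding term is $\vartheta_z\log w+\frac g2\varsigma N_1=\kappa_0$.

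Now integrate by parts. There is no boundary term, since the density is continuous across the circle, vanishes there for type $r$, and decays at infinity by Lemma \ref{lem:dens}. When $u^*$ is also an argument of $F$, the relation $\overline{u^*}=1/u$ produces the second term of $D_j$. The colors $j>r$ follow by complex conjugation, since $\overline{\kk(u,v)}=-\kk(u^*,v^*)$.

Finally remove the smoothing. The measures converge weakly in probability. The symmetrized terms $\kk_\eps(u,v)(F(u)-F(v))$ are bounded and converge off the diagonal, which has no mass. Each other unbounded kernel is at most $C/d(u,v)$ for particles of adjacent types, or $C/d(u)$ for a particle of type $r$. These are uniformly integrable by Lemma \ref{lem:dens}.
\end{proof}

\subsection{Summing over chains}
Let $K^\pm=\kk\pm\frac12$, so that $K^+(u,v)=\frac u{u-v}$ and $K^-(u,v)=\frac v{u-v}$. Define
\[
\Phi_k^\pm=\sum_{\text{chains of length }k}\ \prod_{j=1}^kK^\pm(u_{j-1},u_j),\qquad a_k^+=gP_k,\qquad a_k^-=g(P_{n+1-k}+1).
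\]

\begin{prop}\label{prop:chain}
As distributions on $\C^*$,
\begin{equation}\label{eq:chain}
(\vartheta_z-a^\pm_{k+1})\av{\Phi_k^\pm\Xi}=g\av{\Phi^\pm_{k+1}\Xi}.
\end{equation}
This holds for $\Xi=1$ and $k<n$, and also for $\Xi=\overline{\Phi^\pm_{k'}}$ and $k<k'\le r$.
\end{prop}
\begin{proof}
Multiply every kernel in $\Phi_k^\pm\Xi$ by a smooth cutoff at distance $\delta$, to obtain a function $K_\delta$ of $u/v$. Apply Lemma \ref{lem:loop} and sum over $0\le j\le k$. The operator $\sum_j\vartheta_{u_j}$ annihilates the product of kernels. The terms $\kk(u_j,u_{j\pm1})$ internal to the chain cancel in pairs.

Consider a term $\bar\vartheta_{u_{n-j}}$ acting on the edge between the colors $n-j$ and $n-j\mp1$, and let $v=u^*_{n-j\mp1}$. If $j\pm1\le k$ and $v=u_{j\pm1}$, it cancels against the corresponding term of $D_{j\pm1}$. Otherwise it is supported on $d(u_j,v)\asymp\delta$. It is then dominated as in Lemma \ref{lem:int}, with $(u_j,v)$ as an extra edge or as a new last edge, and so tends to $0$. Since
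\[
|\kk(u,v)(K_\delta(a,u)-K_\delta(a,v))|\le C\,d(a,u)^{-1}d(a,v)^{-1},
\]
Lemma \ref{lem:int} also dominates all remaining terms. We may therefore let $\delta\to0$.

What is left is algebra, based on the identity
\[
\kk(u,v)\big(\kk(a,u)-\kk(a,v)\big)=\kk(a,u)\kk(a,v)-\tfrac14.
\]
Fix $0<j<k$, and put $a=u_{j-1}$, $b=u_{j+1}$ and $F(u)=K^\pm(a,u)K^\pm(u,b)$. Then $F(u)=K^\pm(a,b)(\kk(a,u)-\kk(b,u))$. A pair $\{u,v\}\subset\mc X_j$ thus contributes $g$ times
\[
F(u)\big(\kk(a,v)+\kk(b,v)\big)+F(v)\big(\kk(a,u)+\kk(b,u)\big)-2\kk(u,v)\big(F(u)-F(v)\big)=0 .
\]
For $j=k$ we have $F(u)=K^\pm(a,u)$, and the pair contributes $g$ times
\[
F(u)\kk(a,v)+F(v)\kk(a,u)-2\kk(u,v)\big(F(u)-F(v)\big)=\pm\tfrac12\big(F(u)+F(v)\big).
\]
These terms add up to $\pm\frac g2(N_k-1)\av{\Phi_k^\pm\Xi}$. The points of color $k+1$ contribute $g\av{\Phi^\pm_{k+1}\Xi}\mp\frac g2N_{k+1}\av{\Phi_k^\pm\Xi}$. Finally, \eqref{eq:N} gives
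\begin{equation}\label{eq:ak}
\kappa_0+\dots+\kappa_k\pm\tfrac g2(N_k-N_{k+1}-1)=a^\pm_{k+1}.\qedhere
\end{equation}
\end{proof}

A chain of length $n$ ends at $z^*$, so $\Phi_n^+=(z/z^*)\Phi_n^-$. Iterating \eqref{eq:chain} yields the hypergeometric equation
\begin{equation}\label{eq:ode}
\prod_{i=1}^n(\vartheta_z-gP_i)H=|z|^2\prod_{i=1}^n(\vartheta_z-gP_i-g)H.
\end{equation}
It holds on all of $\C^*$, including the unit circle. This is how the boundary condition enters.

\section{The one-point function in every rank}

\subsection{Solving the differential equation}
We keep the assumptions of Section \ref{sec:ode}. The transform $\hat H(\lambda)=\int H(z)|z|^{-2\lambda}\d z$ is holomorphic for $g(P_n+1)<\Re\lambda<gP_1$, and bounded on closed substrips. This strip has width larger than $1$, and \eqref{eq:ode} reads
\[
\prod_i(\lambda-gP_i)\,\hat H(\lambda)=\prod_i(\lambda-1-g-gP_i)\,\hat H(\lambda-1).
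\]
We claim that, for some constant $\mc K=\mc K(P)$,
\begin{equation}\label{eq:mellin}
\hat H(\lambda)=\mc K\prod_{i\le m}\beta\Big(P_i-\frac\lambda g\Big)\prod_{j>m}\beta\Big(\frac\lambda g-1-P_j\Big),\qquad \beta(x)\coloneqq\frac{\Gamma(gx)}{\Gamma(1+g+gx)}.
\end{equation}
Indeed the product satisfies the same recursion. It has neither zeros nor poles in the strip, and has size $|\lambda|^{-n(1+g)}$ at infinity. The quotient therefore extends to an entire $1$-periodic function of polynomial growth, which is constant.

\subsection{Operator Product Expansions}
For $1<x<1/g$, the complex beta integral gives
\begin{equation}\label{eq:J}
\int|K^+(u,v)|^2|u-v|^{2g}|v|^{2g(x-1)}\d v=J(x)|u|^{2gx},\qquad J(x)=\Lambda\frac{l(gx-g)}{l(gx)}.
\end{equation}

\begin{lemma}\label{lem:ope}
Let $1\le k\le m$. If $k\ge2$, assume that $\nu_{k-1}>1$, that $P_{k1}<1/g$, and that $\nu_i\ge2$ for $i>m$. Then as $z\to0$,
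\[
|z|^{-2gP_k}\av{|\Phi^+_{k-1}|^2}\longrightarrow\mc U(P-\epsilon_k)\prod_{j<k}\big(-J(P_{kj})\big).
\]
\end{lemma}
\begin{proof}
The bracket is a sum over pairs of chains $\bu,\bv$. Write $K(\bu)$ for the product of the kernels along $\bu$. The expectation in \eqref{eq:dens} is bounded uniformly in $z$ and $\bu$: bound each $Z_j^\bu$ from below by the mass of a ball near $\{t=1\}$ that avoids the particles. Since $e^{-2gG(u,v)}\le|u-v|^{2g}$, the density of one chain is at most
\[
C|z|^{2gP_1}\prod_{1\le j<k}|u_j|^{2g(\nu_j-1)}|u_{j-1}-u_j|^{2g}.
\]
Apply \eqref{eq:J} successively to $u_{k-1},\dots,u_1$. The integral of $|K(\bu)|^2$ against this bound is $C|z|^{2gP_k}\prod_{j<k}J(P_{kj})$. We may thus use dominated convergence with the ratios $u_j/z$ fixed.

In this limit, the shifted measures converge to those of the weight $P-\epsilon_k\in\mc C$, in probability and in total variation. Indeed their densities with respect to the limit measures tend to $1$ and are bounded outside $\{|u|\le C|z|\}$. By scaling, the mass of that disk is a tight variable times the exponential of a Brownian motion with negative drift, taken at time $-\log|z|$. Hence the expectation in \eqref{eq:dens}, divided by $w(z)$, tends to $(-1)^{k-1}\mc U(P-\epsilon_k)$. The terms $\bu=\bv$ therefore give the stated limit.

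For $\bu\ne\bv$, bound $|K(\bu)K(\bv)|$ by $|K(\bu)|^2\min(1,|K(\bv)/K(\bu)|)$ plus the symmetric term. Given $\bu$, the other particles are sampled from the normalized shifted measures. In probability they stay away from $0$ and from one another. At the first index with $v_j\neq u_j$, the factor $K^+(u_{j-1},v_j)$ tends to $0$, while the other factors are tight. So these terms vanish in the limit.
\end{proof}

By Proposition \ref{prop:chain} and its complex conjugate,
\[
\av{|\Phi^+_{k-1}|^2}=g^{2-2k}\prod_{j<k}(\vartheta_z-gP_j)^2H.
\]
Invert the transform \eqref{eq:mellin}; the integral converges absolutely since $2k-2<n$. As $gP_{k1}<1$, the first pole met on the right is $\lambda=gP_k$. We compare its residue with Lemma \ref{lem:ope}, using
\[
\beta(x)=\frac{f(x)}{g\,f(x+1)},\qquad -\frac{x^2\beta(-x)}{J(x)}=\frac{f(x)}{g\Lambda\,f(x-1)}.
\]
With $\mc K'=\mc K/(\pi g^{n-1}\Gamma(1+g))$, the result is
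\begin{equation}\label{eq:shift}
\mc U(P-\epsilon_k)=\mc K'\Lambda^{1-k}\,\mc F(P-\epsilon_k)/\mc F(P).
\end{equation}
The inversion $u\mapsto u^*$ exchanges $|K^+|$ and $|K^-|$. The same argument as $z\to\infty$ thus gives \eqref{eq:shift} for $k\le r$, with $P+\epsilon_{n+1-k}$ in place of $P-\epsilon_k$ and the same $\mc K'$. For $k\ge2$ the assumptions are now $\nu_{n+1-k}>1$, $P_{n,n+1-k}<1/g$, and $\nu_i\ge2$ for $i<m$.

\subsection{Proof of Theorem \ref{thm:main} for odd $n$}
Let $\mc R$ be the ratio of the two sides of \eqref{eq:goal}. It is positive and real analytic on $\mc C$. Since $g<1$, each case of \eqref{eq:shift} holds on a non-empty open set, on which the case $k=1$ also holds. By analytic continuation,
\[
\mc R(P-\epsilon_i)=\mc R(P-\epsilon_1)=\mc R(P+\epsilon_j)\qquad(i\le m<j)
\]
whenever these points lie in $\mc C$.

Let $\mathbf e=\epsilon_1+\dots+\epsilon_m$. Modulo $(1,\dots,1)$ we have $\mathbf e=-\sum_{i\le m<j}(\epsilon_i+\epsilon_j)$, because $m-r=1$. Hence $\mc R(P+\mathbf e)=\mc R(P)$ far from the boundary of $\mc C$, and then on all of $\mc C$ by analyticity.

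Along the line $P+x\mathbf e$ the law of $Z$ is fixed, and $s_j$ becomes $s_j+jx$. By H\"older's inequality, $\log\mc U$ is convex in $x$. The logarithm of the right-hand side of \eqref{eq:goal} has second derivative $O(1/x)$ as $x\to\infty$. The periodic function $\partial_x^2\log\mc R$ is therefore non-negative, so $\mc R$ is constant on the line.

Now decrease $x$ until $s_1\downarrow0$. Then $s_1\mc U(P)$ tends to the function $\mc U(P_2,\dots,P_{n-1})$ of $\sl_{n-2}$. On the right-hand side $s_1f(s_1)\to1$, and the other factors containing $P_1$ or $P_n$ cancel in pairs. By induction from the trivial case $n=1$, we get $\mc R=1$.

The remaining value $g=\frac12$ follows by continuity in $\gamma$ at fixed $P$: the masses are continuous in probability, with locally bounded negative moments. This proves \eqref{eq:goal}, and with it \eqref{eq:FB} and Corollary \ref{cor:FB}.\qed

\subsection{Proof of Theorem \ref{thm:main} for even $n$}\label{sec:even}
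Let $n=2r$. We apply \eqref{eq:goal} for $\sl_{n+1}$ at $(P_1,\dots,P_r,T,P_{r+1},\dots,P_n)$ and let $T\to\infty$. By \eqref{eq:cov}, the fields $Y_1,\dots,Y_{r-1}$ and the trace of $Y_r$ on the circle have the joint law of the unfolded $\sl_n$ fields and $\frac\gamma2\ps{e_r,X}|_{\partial\D}$. We may thus realize $L$ as the chaos of this trace.

We claim that $\bar Z_T\coloneqq2T(gT)^gZ_r/\Gamma(g)$ tends to $L$ in $L^q$, for $1<q<1/g$. By Corollary \ref{cor:FB} and Remy's theorem, $\E[\bar Z_T^q]\to\E[L^q]$. The intensity measure of $\bar Z_T$ converges weakly to $\d\theta$ on the circle. By Girsanov's theorem, $\E[\bar Z_Te^{Y_r(\psi)}]\to\E[Le^{Y_r(\psi)}]$ for all $\psi\in C_c^\infty(\D)$. So $\bar Z_T\to L$ weakly in $L^q$ with convergence of the norms, and the claim follows by uniform convexity.

The negative moments of $\bar Z_T$ are bounded by \eqref{eq:FB}, so we can pass to the limit in \eqref{eq:goal}. By Stirling's formula, the factors of $\mc F$ containing $T$ have a product equivalent to $(T(gT)^g)^{s_r}$. We obtain
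\[
\prod_{j\le r}\Gamma(s_j)\;\E\Big[L^{-s_r}\prod_{j<r}Z_j^{-s_j}\Big]=\Big(\frac{\Gamma(g)}2\Big)^{s_r}\Lambda^{-\sum s_j}\mc F(P),
\]
which is the stated formula.\qed

\section{The $\sl_3$ theory with both potentials}\label{sec:sl3}

Now $n=3$ and $g<\frac18$. We keep $\mathsf M=\mathsf M_1$ on the whole cylinder, so that its masses inside and outside the circle are $A_1$ and $A_2$. For $t\ge0$ we write $b_1(t)$ and $b_2(t)$ for its radial parts at heights $t$ and $-t$. They have drifts $-2g\nu_i$, variances $4gt$ and covariance $-2gt$.

Let $\mc T_a$ be the space of entire functions that are $O(e^{-a|\xi|})$ on every vertical strip. For $\chi\in\mc T_1$ put
\[
\varphi^N_\chi(Z_1,Z_2)=\frac1{2\pi i}\int_{i\R}\chi(\xi)Z_1^\xi Z_2^{N-\xi}\d\xi,\qquad \mc M[\chi]=\E[\varphi_\chi^p(A_1,A_2)].
\]
Moving the contour shows that $\varphi_\chi^N$ and its derivatives in $\log Z_i$ are $O(\min(|Z_1|,|Z_2|)^N)$ for $|\arg Z_i|\le\pi g$. By Lemmas \ref{lem:an} and \ref{lem:min}, $\mc M[\chi]$ is finite and real analytic in $(\nu_1,\nu_2)\in(0,2)^2$. We set
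\[
d_i(\xi)=g(\xi-P_{i1}),\qquad S(\xi)=\prod_{i=1}^3\sin\pi d_i(\xi),
\]
and note that $(P_{11},P_{21},P_{31})=(0,\nu_1,p)$.

\subsection{A difference equation}
\begin{prop}\label{prop:diff}
For $\chi\in\mc T_3$ let $\mc D\chi(\xi)=(p+1-\xi)\chi(\xi)+(\xi+1)\chi(\xi+1)$. Then $\mc M[S\,\mc D\chi]=0$.
\end{prop}
\begin{proof}
By analyticity we may take $\nu_1,\nu_2$ slightly larger than $1$. Then $N=p+1$ is smaller than both $p+\min(\nu_1,\nu_2)$ and $1/g-5$. For $z=e^{i\theta}$ let
\[
Z_1=\int_{|u|<1}(1-u/z)^g(1-\bar u)^g\,\mathsf M(\d u),\qquad Z_2=\int_{|u|>1}(1-z/u)^g(1-1/\bar u)^g\,\mathsf M(\d u).
\]
The integrands have argument at most $\pi g$ in absolute value. Define brackets by \eqref{eq:av}, with $\varphi=\varphi^N_\chi$ and these two complex measures. Every particle $u$ gives a point of color $1$ at $u$ and one of color $2$ at $u^*$. We put $\mc X_0=\{z\}$ and $\mc X_3=\{1\}$.

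\emph{Step 1: the differential equation.} Euler's relation now gives $N$ particles in total. The number of those inside the circle acts on $\chi$ as multiplication by $\xi$. The proof of Lemma \ref{lem:loop}, with $\vartheta_z=-i\partial_\theta$, gives
\[
\kappa_0=g\big(\tfrac N2-\xi\big),\qquad \kappa_1=-\kappa_2=g\varsigma(u)\big(\nu_1(u)-\tfrac{N-1}2\big)=\tfrac g2(\nu_1-\nu_2).
\]
It is the choice $N=p+1$ that makes $\kappa_1$ the same on both sides of the circle.

We must check the analogue of Lemma \ref{lem:int}. The proof of Proposition \ref{prop:chain} now involves at most three particles and three edges. There is one new cutoff error, from $\bar\vartheta_z$. It cancels when $u_2=u_1^*$, and otherwise doubles the edge $(z,u_1)$. By Lemma \ref{lem:min} and the proof of Lemma \ref{lem:dens}, the densities are at most
\[
C\prod_ae^{-c|t_a|}\big(d(u_a)\,d(u_a,z)\,d(u_a,1)\big)^g\prod_{a<b}d(u_a,u_b)^{-4g}.
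\]
We count powers, with $\theta$ integrated. One particle meeting the circle, together with $b\le2$ of the points $z$ and $1$, is an event of codimension $1+b$. At most $1+b$ edges collapse there, and the density vanishes. For a cluster of $k=2$ or $3$ particles, the codimension exceeds the number of collapsing edges by at least $k-1$. The singularity of the density has order at most $2gk(k-1)<k-1$. All terms are therefore integrable.

So \eqref{eq:chain} holds, with $a_i^+=-d_i$ and $a_i^-=g-d_{4-i}$ by \eqref{eq:ak}. Also $\Phi_3^+=z\Phi_3^-$. Let $\phi_k[\chi]$ be the $k$-th Fourier coefficient of $\av{\Phi_3^+}$, and $H_k[\chi]$ that of $\av1$. Then
\[
g^3\phi_k[\chi]=H_k\Big[\chi\prod_i(k+d_i)\Big]=H_{k-1}\Big[\chi\prod_i(k-1-g+d_i)\Big].
\]
The functions $\pi_k=S\prod_i\Gamma(k+d_i)/\Gamma(k+d_i-g)$ are entire, and $\pi_k\chi\in\mc T_1$ for $\chi\in\mc T_3$. The last display shows that $\mc K=\phi_k[\pi_k\chi]$ does not depend on $k\in\mathbb Z$.

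In every seminorm of $\mc T_1$, the function $|k|^{-3g}\pi_k\chi$ equals $S\chi+O(1/k)$ as $k\to+\infty$, and $S(\cdot-1)\chi+O(1/|k|)$ as $k\to-\infty$. The $\phi_k$ are equicontinuous on $\mc T_1$, and $3g<1$. Hence as $k\to+\infty$,
\begin{equation}\label{eq:K}
k^{3g}\phi_k[S\chi]\to\mc K,\qquad k^{3g}\phi_{-k}[S(\cdot-1)\chi]\to\mc K.
\end{equation}

\emph{Step 2: fusion as $z\to1$.} The part of $\av{\Phi_3^+}$ with two distinct particles stays bounded, by the density bound. In the part with $u_2=u_1^*$, the singularity comes from $u_1\to1$. There the Girsanov shift cancels the weights in $Z_1,Z_2$, and the masses tend to $A_1,A_2$. Dominated convergence at scale $|\theta|$ gives
\[
\av{\Phi_3^+}=z\,\mc I(z)\,\E[\partial_2\varphi(A_1,A_2)]-\mc I(1/z)\,\E[\partial_1\varphi(A_1,A_2)]+o(|\theta|^{3g-1}),
\]
where
\[
\mc I(z)=\int_\D(1-z\bar u)^{g-1}(1-u)^{g-1}(1-|u|^2)^{g-1}\d^2u=\pi\sum_{k\ge0}\frac{(1-g)_k^2}{k!^2}B(k+1,g)z^k.
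\]
The coefficients of this series are equivalent to $c_gk^{-3g}$ with $c_g>0$. Average the Fourier coefficients against $\eta(\pm k/T)$, with $\eta\in C_c^\infty(0,\infty)$ and $T\to\infty$. Comparison with \eqref{eq:K} gives
\[
\mc K=c_g\,\E[\partial_2\varphi^N_{S\chi}(A_1,A_2)]=-c_g\,\E[\partial_1\varphi^N_{S(\cdot-1)\chi}(A_1,A_2)].
\]
Shifting $\xi$ by $1$ in the last term, this is the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sl3}}
Assume first that $p<1$, and let $\psi\in\bigcap_a\mc T_a$. A meromorphic solution of $\mc D\chi=\psi$ is $\chi=-\Gamma(-\xi)\Gamma(\xi-p-1)\tilde\chi$, where
\[
\tilde\chi(\xi)=\frac1{2i}\int_{\Re\eta=\Re\xi-\frac12}\frac{\tilde\psi(\eta)\,\d\eta}{\sin\pi(\xi-\eta)},\qquad\tilde\psi(\eta)=\frac{\psi(\eta)}{\Gamma(-\eta)\Gamma(\eta-p)}.
\]
Indeed $\tilde\chi(\xi)+\tilde\chi(\xi+1)=\tilde\psi(\xi)$. If $\tilde\chi(0)=\tilde\chi(p+1)=0$, this recursion shows that $\chi$ has no poles, and then $\chi\in\mc T_3$. By Proposition \ref{prop:diff}, $\mc M[S\psi]$ is thus a linear combination of $\tilde\chi(0)$ and $\tilde\chi(p+1)$. After moving the contours,
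\begin{equation}\label{eq:E}
\mc M[S\psi]=\frac1{2\pi i}\int_{\Re\xi=\nu_1}\psi E\,\d\xi,\qquad E(\xi)=C_1\frac{\Gamma(1+\xi)}{\Gamma(\xi-p)}+C_2\frac{\Gamma(1+p-\xi)}{\Gamma(-\xi)}.
\end{equation}
The constants $C_1,C_2$ are locally determined by two test functions, so they are real analytic in $(\nu_1,\nu_2)$. To show that they vanish we use a tail estimate, proved in Appendix \ref{app:tail}.

\begin{lemma}\label{lem:tail}
Let $\nu_1\in[\frac14,\frac12]$ and let $\nu_2$ be small enough. Let $\Psi$ be smooth, with $\Psi$ and $\Psi'$ decaying faster than any exponential. Then
\[
\E\big[A_1^p\,\Psi(\log(A_1/A_2)-y)\big]=\mathsf c\,e^{\nu_2y}\int_\R e^{\nu_2x}\Psi(x)\,\d x+\mathsf e(y),
\]
where $\mathsf e$ is bounded on $\R_+$ and $\frac1R\int_0^R\mathsf e\to0$ as $R\to\infty$.
\end{lemma}

Take $\Psi(x)=\frac1{2\pi i}\int_{i\R}\frac{S\psi}{\xi-p}e^{(\xi-p)x}\d\xi$, which is allowed since $S(p)=0$. Let $F(y)$ be the expectation in the lemma. As $S(\nu_1)=0$ the main term vanishes, so the Ces\`aro means of $F$ tend to $0$.

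On the other hand $F'(y)=-\mc M[e^{-y(\xi-p)}S\psi]$, and $F(-\infty)=0$ by \eqref{eq:apriori}. Hence \eqref{eq:E} gives
\[
F(y)=\frac1{2\pi i}\int_{\Re\xi=\nu_1}e^{-y(\xi-p)}\frac{\psi E}{\xi-p}\,\d\xi\ \xrightarrow[y\to+\infty]{}\ -\frac{C_2\,\psi(p)}{\Gamma(-p)}.
\]
Thus $C_2=0$ on an open set of weights, and therefore whenever $p<1$. Exchanging $A_1$ and $A_2$ gives $C_1=0$. We conclude that $\mc M[S\psi]=0$.

Write $S=(\xi-\nu_1)S_0$, where $S_0$ has no zero in a strip around $\Re\xi=\nu_1$. Let $\psi_0(\xi)=e^{\xi^2-y\xi}$. We approximate $\psi_0/S_0$ on the lines $\Re\xi=\nu_1\pm\eps$ by its vertical convolutions with narrow Gaussians, which belong to $\bigcap_a\mc T_a$. By \eqref{eq:apriori} we can pass to the limit, so $\mc M[(\xi-\nu_1)\psi_0]=0$ for all $y\in\R$.

Consider the image of the measure $A_1^{\nu_1}A_2^{\nu_2}\,\d\P$ under $\log(A_1/A_2)$. We have shown that its convolution with a Gaussian is constant. It is therefore a multiple of Lebesgue measure. By Lemma \ref{lem:tail}, the multiple is $\mathsf c$ on an open set of weights. By analyticity, $\mc M[\chi]=\mathsf c\,\chi(\nu_1)$ for all $\chi\in\mc T_1$ and all $\nu_1,\nu_2\in(0,1)$. After the change of variables $a_1=e^cA_1$, this is Theorem \ref{thm:sl3}.\qed

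\appendix
\section{Proofs of the technical estimates}

\subsection{Integrability of chains (Lemma \ref{lem:int})}\label{app:int}
For distinct particles $\bu$, let $W(\bu)=\prod_{a\ge1}\varpi_{j_a}(u_a)\prod_{0\le a<b}e^{C^\perp_{ab}}$, where $C^\perp$ is the lateral covariance. Let $\mathsf L^\bu_j$ be the lateral chaos shifted by $\bu$ and $z$.

\begin{lemma}\label{lem:dens}
The density of $\bu$ in \eqref{eq:av} is at most $CW(\bu)e^{-c\sum|t_a|}$ in absolute value. This holds locally uniformly in $z$, and uniformly in the smoothing of Lemma \ref{lem:loop}. If one more particle, of type $j$, is integrated over a set $B$ within distance $1$ of $\bu$, the bound gains a factor $C_\eps\E[1\wedge\mathsf L_j^\bu(B)]^{1-\eps}$ for any $\eps>0$.
\end{lemma}
\begin{proof}
Apply Girsanov's theorem to the lateral fields only. The density becomes a constant times $W(\bu)\,\E[\varphi(Z^\bu)\prod_ae^{b_{j_a}(t_a)}/Z^\bu_{j_a}]$. Bound $Z_j^\bu$ from below by the mass of a ball of fixed size near height $t$, away from the circle and from all points. This shows that $1/Z^\bu_j$ and $\Theta=\sup_{|t'-t|\le1}e^{b_j(t')}/Z^\bu_j$ have uniformly bounded moments of all orders. By the negative drift, the moments of $\Theta$ decay exponentially in $|t|$. Since $\mathsf M^\bu_j(B)/Z^\bu_j\le(1+\Theta)(1\wedge\mathsf L^\bu_j(B))$, both claims follow from H\"older's inequality.
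\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:int}]
Reflect the points of colors $>r$. The chains become at most two \emph{strands} $\bu,\bv$, each with at most one particle of each type. They may share particles, and may be joined by the middle edge $(u_r,v_r^*)$. Note that $d(u_r,v_r^*)\ge d(u_r)\vee d(v_r)$.

Let $\Pi(\bu)=\prod d(u_{j-1},u_j)^{-1}$. For one strand we have $W\le C\,\Pi^{-2g}d(u_r)^g$. Hence
\begin{equation}\label{eq:one}
\Pi(\bu)^q\,d(u_r)^{-1-\theta}\quad\text{is integrable for }q<2+2g\text{ and }\theta<g.
\end{equation}
Factors involving an absent particle are omitted. A particle that does not appear in a bound is integrated out by Euler's relation. Without an extra edge, the lemma now follows from $\Pi(\bu)\Pi(\bv)\le\Pi(\bu)^2+\Pi(\bv)^2$. Below we decompose dyadically and use the second part of Lemma \ref{lem:dens}. All inequalities between exponents are strict, so we omit $\eps$.

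\emph{An extra edge $(u_j,w)$, with $w\ne u_i$ of type $i=j\pm1$.} Take $q$ just below $2+2g$. Its conjugate exponent satisfies $q'<2$, and also $q'<1+g$ if $g>\frac12$. By Young's inequality and \eqref{eq:one}, it suffices to integrate $\Pi(\bu)^{q'}d(u_j,w)^{-q'}/d(u_r)$.

Put $\Delta=d(u_j,u_i)$. If $g<\frac12$, or if $\varrho<\Delta/2$, the ball of radius $\varrho$ around $u_j$ has mean $\mathsf L_i^\bu$-mass at most $C\varrho^{2+2g}(\varrho+\Delta)^{-4g}$. The integral over $w$ thus costs $C(1+\Delta^{2-2g-q'})$ if $g<\frac12$, and $C\Delta^{-q'}$ if $g>\frac12$. After multiplication by $\Delta^{2g-q'}$, the power of $\Delta$ exceeds $-2$ in both cases.

\emph{An extra edge $(u_r,w^*)$, with $w\ne v_r$ of type $r$.} If $w\ne u_r$, the product over the edges is at most
\[
\Pi(\bv)^2d(v_r)^{-1-\theta}+\Pi(\bu)^2d(u_r)^{\theta-1}d(u_r,w^*)^{-2}.
\]
If $w=u_r$, it is at most $(\Pi(\bu)^2+\Pi(\bv)^2)/(d(u_r)\,d(u_r,v_r^*))$. We are left with one strand ending at a particle $u$, and another particle $w\ne u$. With $\varrho=d(u,w^*)$, we must integrate $\Pi^2$ times
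\[
d(u)^{\theta-1}\varrho^{-2}+d(u)^{-1}\varrho^{-1}+d(w)^{-1}\varrho^{-1}.
\]
Let $B$ be the ball of radius $d(u)/2$ around $u$. Outside $B$, the intensity of $\mathsf L_r^\bu$ is at most $Cd(w)^g\varrho^{-2g}$. The integral over $w\notin B$ is then at most $C(d(u)^{\theta-1-g}+d(u)^{-1})$, which is covered by \eqref{eq:one}.

On $B$ the covariance is $4g\log\frac{d(u)}{d(w,w')}+2g\log\frac1{d(u)}+O(1)$. Kahane's inequality, scaling and \eqref{eq:mom} give $\E[\mathsf L^\bu_r(B)^\eta]\le Cd(u)^{2\eta-g\eta^2}$ for $\eta<1\wedge(\frac1g-1)$. So we need $g+\theta+2\eta-g\eta^2>2$. As $\theta$ and $\eta$ approach their upper limits, the left-hand side tends to $2+g$ or to $g+1/g$. Both exceed $2$.
\end{proof}

\subsection{Joint tails of the two areas (Lemma \ref{lem:tail})}\label{app:tail}
We use the notation of Section \ref{sec:sl3}, and put $M_i=\max b_i$. Each $M_i$ is exponential with parameter $\nu_i$.

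\begin{lemma}\label{lem:min}
Let $\nu_1,\nu_2\in(0,2)$. Then $\E[\min(A_1,A_2)^q]<\infty$ for $0<q<p+\min(\nu_1,\nu_2)$. If also $q<1/g-5$, the bound is uniform under the lateral shifts of at most three particles. Moreover, for small $\eps>0$,
\begin{equation}\label{eq:apriori}
\E\big[A_1^{\nu_1}A_2^{\nu_2}e^{-\eps|\log(A_1/A_2)|}\big]<\infty.
\end{equation}
\end{lemma}
\begin{proof}
The processes $e^{\nu_2b_2}$ and $e^{pb_1+\nu_2b_2}$ are martingales, as are their images under $1\leftrightarrow2$. Stopping them at the successive hitting times gives
\[
\P(M_1\ge a,\ M_2\ge b)\le e^{-pa-\nu_2b}+e^{-\nu_1a-pb}.
\]
Condition on $(b_1,b_2)$. By Minkowski's inequality and \eqref{eq:mom}, with $\beta=0$ or $\beta=6$, the $L^{q\vee1}$ norm of $A_i$ is at most $C\sum_k\sup_{[k,k+1]}e^{b_i}$. This is $e^{M_i}$ times a variable with moments of all orders. The claims follow from H\"older's inequality, after summing over the integer parts of $M_1$ and $M_2$.
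\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tail}]
Let $T$ be the time at which $b_1$ is maximal. Write $A_2=A'+A''$, where $A'$ is the contribution of $\{|t|\le T+1\}$.

\emph{Step 1: the statement with $A'$ in place of $A_2$.} We use Williams' decomposition \cite{Wi}, as in \cite{KRV,Ce1}. Given $M_1=a$, the process $b_1$ has drift $+2g\nu_1$ until it hits $a$ at time $T$. Seen from $T$, it consists of two Brownian motions with negative drift conditioned to stay negative, the backward one being stopped at its last visit to $-a$. Since $b_2+\frac12b_1$ is independent of $b_1$, the process $b_2$ has drift $-2gp$ before $T$.

We claim that $(e^{-a}A_1,A')$ can be coupled with a fixed pair of independent variables $(I,A^\sharp)$. The logarithms differ by at most $e^{-ca}$, outside an event of probability $Ce^{-ca}$. Here $A^\sharp$ has the law \eqref{eq:FB} with $\nu=p$, and $c>0$ does not depend on $\nu_2$.

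Indeed, up to such errors, $A'$ depends only on the window $\{|t|\le\eps a\}$, and $e^{-a}A_1$ only on $\{|t-T|\le\eps a\}$. For small $\eps$, and outside an event of exponentially small probability, the first window ends before $b_1$ hits $a/3$. The second starts after $b_1$ hits $2a/3$, and the two are at distance at least $\eps a$. The radial parts decouple by the strong Markov property. The lateral field is independent of them, and is a linear image of Ornstein--Uhlenbeck processes in $|t|$ with rates $1,2,\dots$. It therefore decouples exponentially fast in total variation. This proves the claim.

The variable $e^{-a}A_1$ has a bounded second moment. Integrate against $\nu_1e^{-\nu_1a}\d a$, and take $\nu_2<c$. By dominated convergence, as $y\to\infty$,
\begin{align*}
\E[A_1^p\Psi(\log(A_1/A')-y)]&=\nu_1\int_\R e^{\nu_2a}\,\E[I^p\Psi(a+\log(I/A^\sharp)-y)]\,\d a+o(1)\\
&=\nu_1\E[I^{\nu_1}]\;\E[(A^\sharp)^{\nu_2}]\;e^{\nu_2y}\int_\R e^{\nu_2x}\Psi(x)\,\d x+o(1).
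\end{align*}
By Corollary \ref{cor:FB},
\[
\nu_1\E[I^{\nu_1}]=\lim_{\eps\downarrow0}\eps\,\E[A_1^{\nu_1-\eps}]=\frac{\Lambda^{\nu_1}\Gamma(1-g\nu_1)}{f(\nu_1)},\qquad
\E[(A^\sharp)^{\nu_2}]=\frac{\Lambda^{\nu_2}\Gamma(1-g\nu_2)f(\nu_1)}{f(p)}.
\]
The product of these two numbers is $\mathsf c$.

\emph{Step 2: the contribution of $A''$.} We show that if $|\Theta'(x)|\le Ce^{-|x|}$, then
\begin{equation}\label{eq:last}
\sup_{y}\ \E\big[A_1^p\,|\Theta(\log(A_1/A_2)-y)-\Theta(\log(A_1/A')-y)|\big]<\infty.
\end{equation}
Applied to $\Psi$ and to a primitive of $\Psi$, this completes the proof.

For integers $a\ge0$ and $b$, let $\sigma$ be the hitting time of $a$ by $b_1$, and let $\sigma'$ be the first time $t\ge\sigma$ with $b_2(t)\ge b$. Consider the event
\[
E_{a,b}=\{\lfloor M_1\rfloor=a,\ \lfloor\textstyle\max_{t\ge\sigma}b_2\rfloor=b\}.
\]
With $I_a=e^{-a}A_1$ and $\eps<\nu_2$ small, the integrand in \eqref{eq:last} is at most
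\[
Ce^{pa-\eps|a-y|}\,I_a^p\,(I_a+1/I_a)^\eps\,(A_2+1/A')^\eps\min(1,A''/A').
\]
Tilt the measure by the martingale $e^{pb_1+\nu_2b_2}$ up to $\sigma$, and then by $e^{\nu_2b_2}$ up to $\sigma'$. On $E_{a,b}$, the original measure has density at most $e^{-pa-\nu_2b}$ with respect to the tilted one.

Under the tilted measure, the drift of $(b_1,b_2)$ is $2g(p,-\nu_1)$ before $\sigma$. It is $2g(-p,\nu_2)$ between $\sigma$ and $\sigma'$, and $2g(-\nu_1,-\nu_2)$ afterwards. None of these vanishes. Hence on $E_{a,b}$ the variables $I_a^{\pm1}$, $1/A'$, and $e^{-b}$ times the part of $A_2$ after $\sigma$, are bounded in $L^6$. The part of $A_2$ before $\sigma$ has a bounded moment of order $\nu_1/2$.

By H\"older's inequality, $E_{a,b}$ contributes at most $Ce^{-\eps|a-y|}e^{-\nu_2b}\min(e^b,e^{\eps b})$. The sum over $a$ and $b$ is bounded uniformly in $y$.
\end{proof}

\end{document}
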